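\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{deff}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\en}{\mathbf e}

\title[Global regularity for negative mass vacuum spacetimes]{Global regularity for negative mass vacuum spacetimes of Eguchi--Hanson type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 4+1 dimensional Einstein vacuum equations with negative cosmological constant in biaxial Bianchi IX symmetry. Dafermos and Holzegel conjectured that small perturbations of the Eguchi--Hanson--AdS soliton in this class form naked singularities. We disprove the conjecture: all smooth, asymptotically regular data of Eguchi--Hanson type with negative mass have a globally smooth development with complete conformal infinity. We first show that the soliton is the unique minimizer of the mass in the symmetry class, as conjectured by Clarkson and Mann, and that the excess mass controls the energy of the perturbation. We then show that bounded energy implies global regularity. It follows that the soliton is stable in the energy norm. We also prove that it is the only static solution in the class. The same results hold for the five dimensional Horowitz--Myers soliton.
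\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction and previous results}
We study Lorentzian metrics in 4+1 dimensions that solve the vacuum equations with cosmological constant $-6$,
\begin{equation}\label{EVE}
\mathrm{Ric}(g)=-4g.
\end{equation}
Conformal infinity $\cI$ is timelike, and we keep its conformal metric fixed. Weak cosmic censorship asserts that $\cI$ is complete for generic data.

Clarkson and Mann \cite{CM} found static solutions of \eqref{EVE} with $\cI=\R\times S^3/\mathbb Z_n$, $n\ge3$, called the Eguchi--Hanson--AdS solitons. Their mass $\bar M$ is negative. Dafermos and Holzegel \cite{DH} considered perturbations with the biaxial Bianchi IX symmetry of \cite{BCS}. Such a perturbation cannot lose its excess mass through $\cI$, and its mass is too low for a black hole. This made it a candidate for a generic violation of cosmic censorship in vacuum.

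Dold \cite{Dold} gave a rigorous proof that no horizon forms from data of negative mass. He was left with two possibilities: either the solution is globally regular, or a first singularity appears at the centre. Three conjectures are recorded in \cite[\S\S1.3--1.4]{Dold}.
\begin{enumerate}
\item[(A)] (Dafermos--Holzegel) Small perturbations of the soliton form a naked singularity at the centre, and $\cI$ is future incomplete.
\item[(B)] (Clarkson--Mann) Data of Eguchi--Hanson type have mass $M\ge\bar M$, with equality only for the soliton.
\item[(C)] (Dafermos--Holzegel) There is no regular static solution with $\bar M<M<0$.
\end{enumerate}
Statement (B) was known for small perturbations \cite{CM,DH}. Linear scalar waves on the soliton were studied in \cite{DHKM}. In this paper we disprove (A), prove (B), and prove (C) for solutions of Eguchi--Hanson type.

Our proofs also cover the soliton of Horowitz and Myers \cite{HM}. For that soliton, heuristic arguments \cite{DHMS} and numerical evolutions \cite{CLT} have pointed to the absence of collapse at low mass. Only our dynamical results are claimed as new in that case. See \cite{BCHMN,BH} for the mass inequality and \cite{GSW} for static uniqueness.

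The approach comes from the work of Chen and Zhou \cite{CZ} on the cylindrically symmetric Einstein--Klein--Gordon system, which builds on \cite{CTZ,AGS}. They reduce to a radial 2+1 dimensional system whose fields do not vanish on the axis. The equation for the area radius contains no derivatives of those fields, so the energy already controls the coefficients of the wave operator. A bound for first derivatives, weighted by a power of the radius, then gives regularity. This idea applies here because the centre of an Eguchi--Hanson spacetime has codimension two.

Another close result is the mass gap theorem of Cicortas \cite{Ci}. It gives global regularity below the black hole threshold for a circularly symmetric massless scalar field in 2+1 dimensions with negative cosmological constant, as conjectured in \cite{BJ}. Neither theorem covers our system. Its potential is exponential and has no sign, and the mass is not visibly a positive energy: the Hawking mass tends to $-\infty$ at the centre. We overcome this with an identity that writes $M-\bar M$ as the integral of a sum of squares (Proposition \ref{identity}).

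\subsection{The 4+1 dimensional spacetimes with a bolt}
A parameter $\kappa\in\{0,1\}$ distinguishes two choices of orbit $\mathcal O$.
\begin{itemize}
\item For $\kappa=1$ (Eguchi--Hanson type), $\mathcal O=S^3/\mathbb Z_n$ with $n\ge3$. The unit round metric is $\gamma+\eta^2$, where $\eta$ is dual to the unit Hopf field and $\gamma$ is the metric of curvature $4$ on the base $S^2$.
\item For $\kappa=0$ (Horowitz--Myers type), $\mathcal O=T^2\times S^1$. Here $\gamma$ is a flat metric on $T^2$, and $\eta$ is the length element of a circle of length $2\pi/n$, with $n>0$ real.
\end{itemize}
In both cases $\mathcal O$ is a circle bundle with fibres of length $2\pi/n$. Let $\Sigma$ be the associated plane bundle. Its zero section is the centre, or \emph{bolt}. We consider metrics
\begin{equation}\label{ansatz}
g=h+a^2\gamma+b^2\eta^2,
\end{equation}
where $h$, $a$, $b$ live on the two dimensional orbit space. We write
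\[
\rho=r^3=a^2b,\qquad \psi=\log a,\qquad B=\log(a/r),\qquad q=b^2/a^2=e^{-6B}.
\]
The Hawking mass is $m=\frac12r^2(\kappa+r^2-|\nabla r|^2)$.

Quantities that belong to the soliton carry a bar. With $a_0^2=n^2/4-\kappa$ and $\bar q=1-a_0^4/\bar a^4$, the soliton is
\begin{equation}\label{soliton}
\bar g=-(\kappa+\bar a^2)dt^2+\frac{d\bar a^2}{(\kappa+\bar a^2)\bar q}+\bar a^2\gamma+\bar a^2\bar q\,\eta^2,\qquad \bar a\ge a_0 .
\end{equation}
Its Hawking mass tends to $\bar M=-a_0^4/6$ at infinity. Barred quantities are always regarded as functions of $\rho=\bar a^3\bar q^{1/2}$.

\subsection{The Cauchy data}
\begin{deff}\label{data}
An admissible data set is a smooth solution of the constraint equations for \eqref{EVE} on $\Sigma$, of the form
\[
g_0=ds^2+a^2\gamma+b^2\eta^2,\qquad K=K_0\,ds^2+a\dot a\,\gamma+b\dot b\,\eta^2,
\]
whose coefficients depend only on the distance $s$ from the bolt, and which has the following behaviour as $s\to\infty$. We have $r_s/r\to1$, and the functions
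\[
r_s/r,\qquad \dot r,\qquad r^4B,\qquad r^5\dot B
\]
are smooth functions of $r^{-2}$ up to $r^{-2}=0$. The data are called untrapped if $r_s>|\dot r|$ for all $s>0$.
\end{deff}

A dot stands for the derivative along the unit normal, so $\dot r,\dot B,\dot\rho,\dot\psi$ are obtained from $\dot a,\dot b$ by the chain rule. The conditions at infinity serve as compatibility conditions for the Dirichlet problem $B|_{\cI}=0$. The mass is $M=\lim_{s\to\infty}m$, which is finite by \eqref{ms} below. We will see that data with $M<0$ are untrapped.

On untrapped data $\rho\in[0,\infty)$ is a global radial coordinate. We set
\begin{equation}\label{free}
\sigma=\frac{\dot\rho}{\rho_s},\qquad \phi=B-\bar B=\psi-\bar\psi,\qquad P=\frac{\dot B-\sigma B_s}{(1-\sigma^2)\rho_s},
\end{equation}
and measure the distance from the soliton by the energy
\begin{equation}\label{energy}
E=\int_0^\infty(1+r^4)\left(\phi_\rho^2+(1-\sigma^2)P^2\right)\rho\,d\rho .
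\end{equation}
The function $\sigma$ describes the tilt of the slice. The functions $\phi$ and $P$ are the free data (Remark \ref{freedata}).

\subsection{The problem of global well-posedness}
Our main result is the following.

\begin{theorem}\label{main}
For every admissible data set with $M<0$ there is a smooth solution $g$ of \eqref{EVE} on $\R\times\Sigma$, of the form \eqref{ansatz}, which induces the data on $\{t=0\}$ and has these properties.
\begin{enumerate}
\item[(i)] The metric $r^{-2}g$ extends smoothly to $\cI=\R\times\mathcal O$ and induces there the complete metric $-dt^2+\gamma+\eta^2$. Every slice of constant $t$ is admissible and has mass $M$.
\item[(ii)] Every radial light ray crosses between the bolt and $\cI$ in a $t$-interval of uniformly bounded length. The $t$-lines in the bolt have infinite proper length in both directions.
\end{enumerate}
\end{theorem}

The solution is unique in the gauge of Section 2. For $\kappa=1$, data of Eguchi--Hanson type have a unique maximal symmetric development with $B|_{\cI}=0$, see \cite[\S1.2]{Dold}. By Theorem \ref{main}, conjecture (A) therefore fails for every admissible perturbation of negative mass.

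\begin{theorem}\label{mass}
Every admissible data set has $M\ge\bar M$. Equality holds exactly for slices of the soliton.
\end{theorem}

\begin{theorem}\label{stable}
For each $M_0<0$ there is $C=C(\kappa,n,M_0)$ such that the solutions of Theorem \ref{main} with $M\le M_0$ satisfy
\[
\sup_{t\in\R}E(t)\le C\,E(0).
\]
Moreover, all untrapped admissible data with sufficiently small $E$ have $M\le\bar M/2$.
\end{theorem}

\begin{theorem}\label{static}
Let $(g_0,0)$ be admissible, and let $N=N(s)$ be a smooth positive function on $\Sigma$. If $-N^2dt^2+g_0$ solves \eqref{EVE}, then it is the soliton, up to a rescaling of $t$.
\end{theorem}

\begin{remark}
All four theorems concern the symmetry class \eqref{ansatz}. Weaker fall-off than ours is allowed in \cite{Dold}. Theorem \ref{mass} extends to that fall-off (Remark \ref{weak}), but we evolve admissible data only. Theorem \ref{stable} does not exclude turbulent growth of higher norms as $t\to\infty$. Theorem \ref{apriori} shows that the norm one derivative above the energy grows at most exponentially.
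\end{remark}

Section 2 derives the reduced equations. Section 3 bounds the energy by the mass and proves Theorem \ref{mass}. Section 4 passes from the energy bound to Theorems \ref{main} and \ref{stable}. Section 5 treats static solutions.

\section{The reduced system}

Let
\[
U=12+\kappa a^{-2}(8-2q),\qquad V=4+\kappa a^{-2}(4-2q),\qquad \tilde U=a^{-4}U,\qquad \tilde V=a^{-4}V.
\]
Since $q=\rho^2e^{-6\psi}$, these are functions of $(\rho,\psi)$. They satisfy
\begin{equation}\label{UV}
\partial_\psi\tilde U=-12\tilde V,\qquad U=12+\kappa r^{-2}(8e^{-2B}-2e^{-8B})\le12+6\kappa r^{-2}.
\end{equation}

The Ricci eigenvalues of an orbit are $\kappa a^{-2}(4-2q)$, counted twice, and $2\kappa a^{-2}q$. The mixed components of \eqref{EVE} hold identically, and the components along the orbits are
\begin{equation}\label{waves}
\Box_h\rho=\rho U,\qquad \mathrm{div}_h(\rho\,d\psi)=\rho V.
\end{equation}
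On the orbit space, the trace-free part of \eqref{EVE} says that the symmetric tensor
\[
\rho\,(2a^{-1}\nabla^2a+b^{-1}\nabla^2b)=\nabla^2\rho-4\,d\rho\,d\psi+6\rho\,d\psi^2
\]
is a multiple of $h$. Put $F=|\nabla\rho|^2$. Given \eqref{waves}, and where $F\ne0$, this is equivalent to
\begin{equation}\label{dF}
dF=\rho U\,d\rho+4F\,d\psi-12\rho\langle d\rho,d\psi\rangle\,d\psi+6\rho|d\psi|^2\,d\rho .
\end{equation}
The remaining trace equation then follows. Indeed, if $\mathrm{Ric}(g)+4g=\chi h$, the contracted Bianchi identity gives $\chi\,d\rho=0$.

The constraint equations are
\begin{align}
\rho_{ss}-K_0\dot\rho&=\tfrac12\rho U+2(\rho_s\psi_s+\dot\rho\dot\psi)-3\rho(\psi_s^2+\dot\psi^2),\notag\\
\dot\rho_s-K_0\rho_s&=2(\rho_s\dot\psi+\dot\rho\psi_s)-6\rho\psi_s\dot\psi .\label{mom}
\end{align}
With $F=\rho_s^2-\dot\rho^2$, they imply the $s$-component of \eqref{dF}. Since
\begin{equation}\label{Fm}
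F=9r^2(r^4+\kappa r^2-2m),
\end{equation}
that component can be written as
\begin{equation}\label{ms}
m_s=r^3\left(r_s(B_s^2+\dot B^2)-2\dot r\dot BB_s\right)+\tfrac16r^3r_s\left(12+6\kappa r^{-2}-U\right).
\end{equation}

\subsection{Equations in $(t,\rho)$ coordinates}
We use the areal gauge of \cite{BCS,BR}, modified to allow a tilted initial slice. Fix a time independent function $\sigma(\rho)$ with $|\sigma|<1$, and take
\begin{equation}\label{gauge}
h=F^{-1}\left(d\rho^2-(c\,dt+\sigma\,d\rho)^2\right).
\end{equation}
Put
\[
P=\psi_t/c,\qquad X=\psi_\rho-\sigma P,\qquad \mu=a^{-4}F,\qquad \lambda=c/\mu,
\]
\[
e_0=\psi_\rho^2+(1-\sigma^2)P^2=X^2+P^2+2\sigma XP .
\]
On a slice of constant $t$ we have $\dot\rho=\sigma\rho_s$ and $\dot\psi=\rho_s(P+\sigma X)$, in agreement with \eqref{free}. The Hodge star of $h$ exchanges $d\rho$ and $c\,dt+\sigma\,d\rho$. Hence \eqref{waves} and the $\rho$-component of \eqref{dF} become
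\begin{gather}
\psi_t=cP,\qquad (P+\sigma X)_t=\rho^{-1}(\rho cX)_\rho-\lambda\tilde V,\label{evol}\\
\lambda_\rho=6\rho e_0\lambda,\qquad c_\rho=\rho\lambda\tilde U.\label{ode}
\end{gather}
We impose
\begin{equation}\label{bc}
c=n^2\lambda\quad\text{at }\rho=0,\qquad 3\lambda/r^2\to1\quad\text{as }\rho\to\infty .
\end{equation}
The first condition excludes a conical singularity, and the second normalizes $t$. The $t$-component of \eqref{dF} is
\begin{equation}\label{constr}
\mathcal C:=(\log\mu)_t+12\rho cXP=0 .
\end{equation}
These equations have the form of a radial 2+1 dimensional Einstein--scalar field system with radius $\rho$. As in \cite{CZ}, the equation that comes from $\Box_h\rho$, here the one for $c$, contains no derivative of the field.

\subsection{Compactified coordinates}
Let $\omega=\bar a^{-2}$, $\beta=1+\kappa\omega$ and $\tau=\rho\omega^2$. For every $\sigma$, the soliton solves \eqref{evol}--\eqref{bc} with $P=0$ and
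\begin{equation}\label{bars}
\bar c=\frac{\beta(2+\bar q)}{\omega^2},\qquad \bar\lambda=\frac1{\omega(2+\bar q)},\qquad \theta:=\rho\bar\psi_\rho=\frac{\bar q}{2+\bar q}.
\end{equation}
Here $\bar q=1-a_0^4\omega^2$, $\tau^2=\omega\bar q$ and $\bar c\simeq1+r^4$. Define
\[
x=\int_0^\rho\frac{d\rho}{\bar c}\in[0,L],\qquad y=L-x .
\]
The bolt is $x=0$, and infinity is $x=L$.

Call a function on $[0,L]$ \emph{even}, or \emph{odd}, if its even, or odd, reflection at both endpoints is smooth. We have $\omega_x=-2\beta\tau$. So $\omega_x^2=4\beta^2\omega\bar q$ is a polynomial in $\omega$ with simple zeros at both ends. It follows that $\omega$ is even, $\tau$ is odd, and
\[
\omega\simeq y^2,\qquad \tau\simeq xy,\qquad \rho\simeq xy^{-3}.
\]
A smooth function of $\rho>0$ is even exactly when it is smooth in $\rho^2$ at the bolt and smooth in $r^{-2}$ at infinity.

Introduce
\begin{gather*}
p=\bar cP,\qquad k=c/\bar c,\qquad j=e^{-4\phi}\lambda/\bar\lambda,\qquad D=\bar c\,(k-j),\\
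\phi=\omega^2w,\qquad p=\omega^2v,\qquad \en=\rho\left(\phi_x^2+(1-\sigma^2)p^2\right).
\end{gather*}
Then $\int_0^L\en\,dx\simeq E$, $F=\bar Fk/j$, and
\begin{equation}\label{hx}
h=\frac{\beta j}{\omega k}\left(dx^2-(k\,dt+\sigma\,dx)^2\right).
\end{equation}
We also set
\begin{align*}
Z&=\frac\beta\omega(V-\theta U)=\frac{8a_0^4\beta\omega}{2+\bar q}+\kappa\beta\left((4-8\theta)e^{-2\phi}-2(1-\theta)\bar qe^{-8\phi}\right),\\
Z_1&=\frac{Z-\bar Z}{\phi},\qquad U_1=\frac{U-\bar U}{\omega\phi}=\kappa\,\frac{8(e^{-2\phi}-1)-2\bar q(e^{-8\phi}-1)}{\phi}.
\end{align*}
Both $U_1$ and $Z_1$ are finite sums of entire functions of $\phi$ with even coefficients. For bounded $\phi$,
\begin{equation}\label{U1}
|U_1|\lesssim\omega^2+|\phi| .
\end{equation}

Equations \eqref{ode} now read
\begin{equation}\label{odex}
\left(\log(\lambda/\bar\lambda)\right)_x=12\theta\phi_x+6\en/\bar c,\qquad (\bar ck)_x=\beta\omega^{-1}\rho jU .
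\end{equation}
Together with \eqref{bc}, they are equivalent to
\begin{align}
\bar c\,(\log j)_x&=\cJ:=6\en-8a_0^4\beta\phi_x,& j(L)&=1,\label{j}\\
D_x&=j\,(\beta\tau wU_1-\cJ),& D(0)&=\bar c(0)j(0)(e^{4\phi(0)}-1).\label{D}
\end{align}
Thus $j$, $D$ and $k=j+D/\bar c$ are determined by $(w,v)$ at each time. From $\bar ck_x=\beta\omega^{-1}\rho(jU-k\bar U)$ we get
\begin{equation}\label{K}
k_x=\tau\omega\cK,\qquad \cK=\frac{\omega jwU_1}{2+\bar q}-\frac{\bar UD}{\beta(2+\bar q)^2}.
\end{equation}
The same formula for $k_x$, with the equation satisfied by $\bar\psi$, gives
\begin{equation}\label{S}
\rho^{-1}(\rho k\bar\psi_x)_x-\bar c\lambda\tilde V=k\bar Z-jZ=\omega^2\cS,\qquad \cS=\frac{\bar ZD}{\beta(2+\bar q)}-jwZ_1 .
\end{equation}
Therefore \eqref{evol} becomes
\begin{equation}\label{phip}
\phi_t=kp,\qquad (1-\sigma^2)p_t=\rho^{-1}(\rho k\phi_x)_x-\sigma(kp)_x-\rho^{-1}(\rho\sigma kp)_x+\omega^2\cS .
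\end{equation}

We remove the singular coefficients by raising the dimension, a device familiar from equivariant wave maps \cite{STZ}. Let $\Sph\subset\R^2\times\R^6$ be the round $7$-sphere of radius $2L/\pi$, and identify $x$ with the distance from $\Sph\cap(\{0\}\times\R^6)$. The smooth $O(2)\times O(6)$-invariant functions on $\Sph$ are the even functions. The smooth invariant one-forms are the odd multiples of $dx$. The volume density is a positive even multiple of $\tau\omega^2\simeq xy^5$.

Assume that $\sigma$ is odd, and let $u=(w,\nabla w,v)$. From now on $\nabla$ is the connection of $\Sph$. We have
\[
\omega^{-2}\rho^{-1}(\rho\phi_x)_x=(\tau\omega^2)^{-1}(\tau\omega^2w_x)_x-4\tau^{-1}(\beta\bar q)_x\,w ,
\]
and the functions $\tau^{-1}(\beta\bar q)_x$ and $(\tau\omega^2)^{-1}(\tau\omega^2\sigma)_x$ are even. So \eqref{phip} is the symmetric hyperbolic system
\begin{equation}\label{system}
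A^0u_t=k\,(A\cdot\nabla u+\cL_0u)+\cF,\qquad \cF=\omega\cK\,\cL_1u+(0,0,\cS),
\end{equation}
on $\Sph$. Here $A^0=\mathrm{diag}(1,1,1-\sigma^2)$, and $\cL_0$ is a smooth, time independent bundle map. For $u=(w,\Phi\,dx,v)$, the first two components of $\cL_0u$ are $v$ and $0$, and
\begin{align}
A\cdot\nabla u&=\left(0,\ \nabla v,\ \mathrm{div}(\Phi\,dx)-2\sigma v_x\right),\notag\\
\cL_1u&=\left(0,\ \tau v\,dx,\ \tau\Phi-2\tau\sigma v-4\beta\bar qw\right).\label{L1}
\end{align}
Finally,
\begin{equation}\label{eQ}
\en=\tau\omega\left(\omega|\nabla w|^2+\omega(1-\sigma^2)v^2+4w\nabla\omega\cdot\nabla w+16\beta^2\bar qw^2\right).
\end{equation}
Hence, for even $w$ and $v$, the function $\cJ$ is odd and $j,D,k,\cK,\cS$ are even.

\begin{proposition}\label{equiv}
An untrapped admissible data set determines an odd $\sigma$ with $\max|\sigma|<1$, and even $w,v$ for which $k>0$. Suppose that $u$ is a smooth invariant solution of \eqref{system} on $I\times\Sph$ with these initial values and with $k>0$. Then \eqref{ansatz} and \eqref{gauge} define a smooth solution of \eqref{EVE} on $I\times\Sigma$ that induces the data. Its slices are admissible and have the same mass. The metric $r^{-2}g$ extends smoothly to $x=L$, where it induces $-dt^2+\gamma+\eta^2$.
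\end{proposition}

\begin{proof}
At the bolt, $a$ and $\dot a$ are even in $s$, while $b$ and $\dot b$ are odd, and $b_s(0)=n$. With Definition \ref{data} and \eqref{free}, this gives the parities at both ends, and $\mu(0)=n^2$. Define $\lambda$ by \eqref{j}. By the $s$-component of \eqref{dF}, $c=\lambda\mu$ solves \eqref{ode} and \eqref{bc}. So $k>0$ on $[0,L)$, and $k(L)=1$.

For a solution, \eqref{evol} gives
\[
\tfrac12\rho\,\partial_te_0=\rho X\psi_{\rho t}+\rho P(P+\sigma X)_t=(\rho cXP)_\rho+\rho c_\rho XP-\rho\lambda\tilde VP .
\]
Differentiate $(\log\mu)_\rho=\rho\tilde U/\mu-6\rho e_0$ in $t$ and use \eqref{UV}. The result is $(c\,\mathcal C)_\rho=0$. Since $\mu=n^2$ at $\rho=0$, we have $\mathcal C=0$ there. So \eqref{constr} holds, and with it \eqref{EVE}.

The metric
\[
g=a^{-4}(\mu^{-1}d\rho^2+\rho^2\eta^2)+a^2\gamma-F^{-1}(c\,dt+\sigma\,d\rho)^2
\]
is smooth at the bolt by parity and by $\mu(t,0)=n^2$. It induces the given $g_0,\dot a,\dot b$, and then also $K_0$, by \eqref{mom}. The statements at infinity follow from \eqref{hx}, from parity, and from $k(L)=j(L)=1$. Finally, \eqref{constr} and \eqref{Fm} give
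\[
m_t=-\tfrac29r^{-2}F\psi_t\,(1-3\rho X)=O(r^{-4})
\]
locally uniformly in $t$, because $\psi_t$ and $1-3\rho X$ are both $O(r^{-4})$. Hence the mass is constant.
\end{proof}

\section{Negative mass controls the energy}

This section concerns a single admissible data set. A prime denotes $\rho\,\partial_\rho$, and no constant depends on $\sigma$. The goal is the following estimate.

\begin{theorem}\label{coercive}
For each $M_0<0$ there is $C=C(\kappa,n,M_0)$ such that every admissible data set with $M\le M_0$ is untrapped and satisfies
\[
C^{-1}E\le M-\bar M\le CE .
\]
\end{theorem}

\subsection{Monotonicity of the Hawking mass}
The first assertion of the next lemma is the observation behind \cite{DH,Dold}.

\begin{lemma}\label{lower}
If $M<0$, then the data are untrapped and
\[
c\ge3f,\qquad f:=r^4+\kappa r^2+2|M| .
\]
In particular $\lambda(0)\ge6|M|/n^2$, and $k\ge k_0$ for a constant $k_0=k_0(\kappa,n,M)>0$.
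\end{lemma}

\begin{proof}
Let $(s_0,\infty)$ be the maximal interval of this form on which $r_s>|\dot r|$. There $m$ is nondecreasing, by \eqref{ms} and \eqref{UV}. So $m\le M<0$, and $r_s^2-\dot r^2\ge r^2$. This forces $s_0=0$.

By \eqref{Fm} we have $F\ge9r^2f$. Hence
\[
(\log c)_r=\frac{3r^5U}{F}\le\frac{4r^3+2\kappa r}{f}=(\log f)_r .
\]
Thus $c/f$ is nonincreasing, and its limit at infinity is $3$.
\end{proof}

\subsection{A mass identity}
We compare the data with the soliton at equal values of
\[
\xi=3b^2+2\kappa q .
\]
On the soliton, $\bar\xi=(3\bar a^2+2\kappa)\bar q$ is a diffeomorphism from $\bar a\in[a_0,\infty)$ onto $[0,\infty)$. Let $\hat a(\xi)$ be its inverse, and set
\[
\hat q=1-\frac{a_0^4}{\hat a^4},\qquad G=(\kappa+\hat a^2)(2+\hat q)^2,\qquad \Theta=\frac{\hat q}{2+\hat q}.
\]
These are functions of $\xi$. By \eqref{bars}, $G(\bar\xi)=\bar\mu$ and $\Theta(\bar\xi)=\bar\psi'$. Differentiation gives
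\[
\hat a\frac{d\xi}{d\hat a}=6\hat a^2(2-\hat q)+8\kappa(1-\hat q),\qquad \hat a\frac{dG}{d\hat a}=(2+\hat q)\,\hat a\frac{d\xi}{d\hat a}.
\]
Therefore
\begin{equation}\label{G}
G(0)=n^2,\qquad G_\xi=2+\hat q,\qquad \xi=(3\hat a^2+2\kappa)\hat q .
\end{equation}

\begin{proposition}\label{identity}
For untrapped admissible data, put $z=(2+\hat q)\psi'$. Then $\mu\le G(\xi)$, and
\begin{equation}\label{sos}
6(M-\bar M)=\int_0^\infty\lambda\left[6G(1-\sigma^2)\rho^2P^2+(6\hat a^2+4\kappa)(z-\hat q)^2+2\kappa(z-q)^2\right]\frac{d\rho}{\rho}.
\end{equation}
\end{proposition}

\begin{proof}
Since $b^2=\rho^2e^{-4\psi}$ and $q=\rho^2e^{-6\psi}$, we have
\[
\xi'=2\xi-4(\xi+\kappa q)\psi',\qquad \rho^2\tilde U=4\xi-2\kappa q^2 .
\]
By \eqref{ode} and \eqref{G},
\[
\lambda^{-1}(\lambda G-c)'=6G(1-\sigma^2)\rho^2P^2+6(\kappa+\hat a^2)z^2+2\hat q\xi-4(\xi+\kappa q)z+2\kappa q^2 .
\]
After we insert $\xi=(3\hat a^2+2\kappa)\hat q$, the right side is the bracket in \eqref{sos}. The function $\lambda G-c=\lambda(G-\mu)$ vanishes at $\rho=0$, so it is nonnegative.

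It remains to find its limit at infinity. By \eqref{Fm},
\[
\mu=e^{-4\phi}\bar\mu-18r^2a^{-4}(m-\bar m),\qquad \bar\mu=9\bar a^2+O(1).
\]
We also have $G_\xi=3+O(\xi^{-2})$ and $\xi-\bar\xi=3\bar a^2(e^{-4\phi}-1)+O(|\phi|)$. So $G(\xi)=e^{-4\phi}\bar\mu+O(|\phi|)$, and
\begin{equation}\label{limit}
G(\xi)-\mu=18r^2a^{-4}(m-\bar m)+O(|\phi|).
\end{equation}
Since $\lambda\sim r^2/3$ and $\phi=o(r^{-2})$, the limit of $\lambda(G-\mu)$ is $6(M-\bar M)$.
\end{proof}

Put $R=\psi'-\Theta(\xi)$. The middle term of the bracket in \eqref{sos} lies between $4GR^2$ and $6GR^2$, and
\begin{equation}\label{phiR}
\phi'=R+\Theta(\xi)-\Theta(\bar\xi).
\end{equation}
We have $0\le\xi\hat q_\xi\lesssim\min(\xi,\xi^{-2})$ and $|\log(\xi/\bar\xi)|\le6|\phi|$. Moreover $\bar\xi\simeq\min(\rho^2,r^2)$. It follows that
\begin{equation}\label{Theta}
|\Theta(\xi)-\Theta(\bar\xi)|\le|\hat q-\bar q|\lesssim e^{12|\phi|}\min(\rho^2,r^{-4})\,|\phi| .
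\end{equation}

\subsection{Pointwise estimates}
\begin{lemma}\label{pointwise}
Consider untrapped admissible data with $E\le E_*$. The following bounds hold with constants that depend on $\kappa,n,E_*$.
\begin{enumerate}
\item[(a)] $|\phi|\lesssim E^{1/2}y^2(1+|\log x|)^{1/2}$. In particular, $e^{C|\phi|}\lesssim x^{-1/4}$ for each fixed $C$.
\item[(b)] $\lambda\simeq\bar\lambda$ and $k\lesssim1$ everywhere. Also $|c_\rho|\lesssim1$ for $x\le L/2$, and $|D|\lesssim1$ for $x\ge L/2$.
\item[(c)] $M-\bar M\lesssim E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\phi(L)=0$, the Cauchy--Schwarz inequality gives $\phi(x)^2\lesssim E\int_x^L\rho^{-1}dx$.

(b) The first equation in \eqref{odex}, with $\theta\lesssim x^2$, gives $|\log(\lambda/\bar\lambda)|\lesssim E^{1/2}+E$. For $x\le L/2$ we then have $c(0)=n^2\lambda(0)\lesssim1$ and $|c_\rho|\lesssim\rho e^{12|\phi|}\lesssim1$. This bounds $k$ there, and it bounds $D(L/2)$. For $x\ge L/2$, the function $j$ is bounded, and so is $wU_1$, by (a) and \eqref{U1}. Also $\int_{L/2}^L|\cJ|\,dx\lesssim E^{1/2}+E$. Hence \eqref{D} bounds $D$, and therefore $k$.

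(c) We have $G\le n^2+3\xi\lesssim1+r^2$ and $\lambda\lesssim1+r^2$. Furthermore
\[
|R|\le|\phi'|+|\hat q-\bar q|,\qquad |z-q|\le3|R|+|\hat q-\bar q|+|q-\bar q| .
\]
By (a) and \eqref{Theta}, $|\hat q-\bar q|\lesssim\min(\rho,r^{-4})|\phi|$ and $|q-\bar q|\lesssim\min(\rho,1)|\phi|$. So \eqref{sos} and (a) give
\[
M-\bar M\lesssim E+\int_0^\infty\min(\rho^2,r^2)\,\phi^2\,\frac{d\rho}{\rho}\lesssim E.\qedhere
\]
\end{proof}

\subsection{The energy estimate}
\begin{proof}[Proof of Theorem \ref{coercive}]
Let $\varepsilon^2=M-\bar M$, so that $0\le\varepsilon^2\le|\bar M|$. By Lemma \ref{lower} and Proposition \ref{identity}, $\lambda G\ge c\gtrsim1+r^4$. Hence \eqref{sos} gives
\begin{equation}\label{Rbound}
\int_0^\infty(1+r^4)\left(R^2+(1-\sigma^2)\rho^2P^2\right)\frac{d\rho}{\rho}\lesssim\varepsilon^2 .
\end{equation}
We have to replace $R$ by $\phi'$.

\emph{Away from the bolt.} Suppose that $|\phi|\le1$ on $[\rho,\infty)$. Integrate \eqref{phiR} from infinity, and use \eqref{Theta} and Gr\"onwall's inequality. This gives
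\begin{equation}\label{far}
|\phi(\rho)|\le C\int_\rho^\infty|R|\,\frac{d\rho}{\rho}\le C_1\varepsilon r^{-2}.
\end{equation}
Fix $\rho_1=r_1^3\ge1$ with $C_1|\bar M|^{1/2}r_1^{-2}\le\frac12$. By continuity, \eqref{far} holds on all of $[\rho_1,\infty)$. Then \eqref{phiR}, \eqref{Theta} and \eqref{Rbound} show that this region contributes $O(\varepsilon^2)$ to $E$. By \eqref{odex}, $\lambda(\rho_1)\lesssim1$.

\emph{Near the bolt.} From \eqref{ode} and Lemma \ref{lower},
\[
6\int_0^{\rho_1}\psi'^2\,\frac{d\rho}{\rho}\le\log\frac{\lambda(\rho_1)}{\lambda(0)}\lesssim1 .
\]
So on $(0,\rho_1]$ we have $|\phi|\lesssim\Lambda:=(1+\log(\rho_1/\rho))^{1/2}$, and therefore $\rho e^{12|\phi|}\lesssim1$. Now \eqref{phiR} and \eqref{Theta} give
\[
|\phi'|\le|R|+C\rho|\phi| .
\]
Gr\"onwall's inequality, started at $\rho_1$, yields
\[
|\phi(\rho)|\lesssim|\phi(\rho_1)|+\int_\rho^{\rho_1}|R|\,\frac{d\rho}{\rho}\lesssim\varepsilon\Lambda .
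\]
Consequently $\int_0^{\rho_1}\phi'^2\,d\rho/\rho\lesssim\varepsilon^2$.

We have proved $E\lesssim\varepsilon^2$. The opposite inequality is Lemma \ref{pointwise}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
We may assume $M<0$. Theorem \ref{coercive} gives $M\ge\bar M$, with equality only if $\phi=P=0$. In that case $j=k=1$. By \eqref{hx} and \eqref{mom}, the data are those of the slice $t=\int\sigma\,dx$ in \eqref{soliton}. Conversely, slices of the soliton have mass $\bar M$.
\end{proof}

\begin{remark}\label{weak}
For Theorem \ref{mass} it is enough to assume at infinity that $r\to\infty$, that $B=o(r^{-2})$, and that $m$ has a finite limit $M$. Indeed, $r_s>|\dot r|$ then holds for large $s$, and if $M<0$ it holds everywhere, as before. Take any positive solution $\lambda$ of the first equation in \eqref{ode}, and put $c=\lambda\mu$. By \eqref{ms},
\[
0\le\left(\log(\lambda r^2a^{-4})\right)'=6\left(B'^2+(1-\sigma^2)\rho^2P^2\right)\le18r^2m'/F .
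\]
So $\lambda$ can be normalized as in \eqref{bc}, and the proof of \eqref{sos} is unchanged. If $M=\bar M$, then $P=R=0$ and $\mu=G$. Then \eqref{phiR} and \eqref{Theta} give $\phi=0$.
\end{remark}

\section{Bounded energy implies global regularity}

Fix an admissible data set with $M<0$. Constants may now depend on $\kappa,n,M$ and $\sigma$. All tensor fields on $\Sph$ are smooth and invariant, and $\|\cdot\|_\ell$ is the norm of $H^\ell(\Sph)$. The main estimate of this section is the following.

\begin{theorem}\label{apriori}
Let $u$ be a smooth solution of \eqref{system} on $[0,t^*)$ with these data and with $k>0$. Then
\[
\|u(t)\|_1\le Ce^{Ct}\left(1+\|u(0)\|_1\right),
\]
where $C$ does not depend on $t^*$.
\end{theorem}

As in \cite{CZ}, the proof rests on a weighted supremum of first derivatives. In our gauge the resulting inequality is linear, so we need neither small energy nor a non-concentration argument.

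\subsection{Weighted estimates}
\begin{lemma}\label{weighted}
Invariant tensor fields satisfy
\begin{equation}\label{radial}
xy^5|T|^2\lesssim\|T\|_0\|T\|_1,\qquad x^{1/2}y^2|T|\lesssim\|T\|_1,\qquad \|T/y\|_0\lesssim\|T\|_1 .
\end{equation}
If $i_1,i_2\ge i\ge0$ and $i_1+i_2\ge i+2$, then
\begin{equation}\label{prod}
\|\omega\,T_1\otimes T_2\|_i\lesssim\|T_1\|_{i_1}\|T_2\|_{i_2}.
\end{equation}
In addition,
\begin{equation}\label{prod1}
\|\omega\tau\,dx\otimes T_1\otimes T_2\|_1\lesssim\|T_1\|_1\|T_2\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
The function $|T|$ depends only on $x$, and $|\partial_x|T||\le|\nabla T|$. So we may treat it as a radial function on a ball in $\R^2$ near $x=0$, and on a ball in $\R^6$ near $y=0$. The first two bounds in \eqref{radial} follow by integrating $\partial_x|T|^2$ and $\partial_x|T|$ from the middle of the interval and applying the Cauchy--Schwarz inequality. The third is Hardy's inequality.

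Expand the left side of \eqref{prod} by the Leibniz rule. In a term with $d$ derivatives on $\omega$, each of the two tensor factors has at least $d$ derivatives to spare, and together they have at least two.

For $x\le L/2$, use the two dimensional embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$. For $x\ge L/2$ there are three cases. If $d=0$, apply the second bound in \eqref{radial} to a factor with a spare derivative. If $d=1$, write $|\nabla\omega|\lesssim y^2\cdot y^{-1}$ and use the second and third bounds. If $d\ge2$, use $H^2\subset L^4$ in six dimensions.

For $x\ge L/2$ the same argument proves \eqref{prod1}, since the case $d=0$ needs only one spare derivative. For $x\le L/2$ the terms are $|T_1||T_2|$, $x|T_1||\nabla T_2|$ and $x|T_2||\nabla T_1|$. They are controlled by $H^1\subset L^4$ and \eqref{radial}.
\end{proof}

Let $[T]_\ell$ be the least constant such that $\|T\otimes T_1\|_i\le[T]_\ell\|T_1\|_i$ for all invariant $T_1$ and all $0\le i\le\ell$. This norm is submultiplicative, and $[T]_0=\sup|T|$. For $\ell\ge2$ and functions $\chi$,
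\begin{equation}\label{mult}
[\omega T]_\ell\lesssim\|T\|_\ell,\qquad [\chi]_\ell\lesssim|\chi(L)|+\|T\|_{\ell-1}\quad\text{if }d\chi=\omega T .
\end{equation}
The first bound is \eqref{prod}. For the second, \eqref{radial} gives $|d\chi|\lesssim x^{-1/2}\|T\|_1$, which bounds $\sup|\chi|$. Then induct on $i$, using $\nabla(\chi T_1)=\chi\nabla T_1+\omega T\otimes T_1$ and \eqref{prod}.

For any smooth invariant $k$ and $\cF$, and any $\ell\ge1$, invariant solutions of the first equation in \eqref{system} satisfy
\begin{equation}\label{lin}
\|u(t)\|_\ell\lesssim\|u(0)\|_\ell+\int_0^t\left(\left([k]_0+[dk]_{\ell-1}\right)\|u\|_\ell+\|\cF\|_\ell\right)dt .
\end{equation}
To see this, multiply the equation by $(A^0)^{-1}$, apply $\nabla^i$ with $i\le\ell$, pair with $A^0\nabla^iu$, and integrate the principal term by parts. The commutators with $k$ are estimated through
\[
\nabla^i(kT)-k\nabla^iT=\sum_{d=0}^{i-1}\nabla^d\left(dk\otimes\nabla^{i-1-d}T\right).
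\]

\subsection{The estimate for $\nabla u$}
\begin{proof}[Proof of Theorem \ref{apriori}]
By Proposition \ref{equiv} and Theorem \ref{coercive}, $E(t)\lesssim1$. So Lemma \ref{pointwise} holds uniformly in $t$. Hardy's inequality
\[
\int_0^{L/2}y^{-5}\phi^2\,dy\le\tfrac14\int_0^{L/2}y^{-3}\phi_y^2\,dy,
\]
together with Lemma \ref{pointwise}(a), gives $\|u\|_0\lesssim1$. Put $\cN=1+\|u\|_1$. By \eqref{radial},
\begin{equation}\label{sup}
xy^5|u|^2\lesssim\cN .
\end{equation}
We claim that
\begin{equation}\label{claim}
\sup\left(|k|+|dk|\right)\lesssim1,\qquad \|\cF\|_1\lesssim\cN .
\end{equation}
The theorem follows from \eqref{claim}, from \eqref{lin} with $\ell=1$, and from Gr\"onwall's inequality. The bound for $k$ itself is in Lemma \ref{pointwise}(b).

\emph{The region $x\le L/2$.} Write $\mathcal E$ for a quantity of the form $Ce^{C|\phi|}$, which may change from line to line. Always $\mathcal E\lesssim x^{-1/4}$. The functions $w$, $j$, $D=\bar c(k-j)$, $\cK$ and $\cS$ are bounded by $\mathcal E$. Hence $|dk|\lesssim x\mathcal E\lesssim1$.

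Next, $|\cJ|\lesssim|u|+x|u|^2$. So \eqref{j}--\eqref{S} give
\[
|\nabla\cK|+|\nabla\cS|\le\mathcal E\left(1+|u|+x|u|^2\right).
\]
In \eqref{L1}, every component of $u$ other than $w$ carries a factor $\tau\simeq x$. Thus
\[
|\cL_1u|\lesssim|w|+x|u|,\qquad |\nabla(\cL_1u)|\lesssim|u|+x|\nabla u| .
\]
Combining these bounds with \eqref{sup}, we find
\begin{align*}
|\cF|+|\nabla\cF|&\lesssim x^{-1/4}\left(1+|u|+x|u|^2+x^2|u|^3+x|\nabla u|\right)\\
&\lesssim x^{-3/4}\cN+\cN|u|+|\nabla u| .
\end{align*}
The last expression has norm $O(\cN)$ in $L^2(x\,dx)$.

\emph{The region $x\ge L/2$.} Here $y^2|w|\lesssim1$ by Lemma \ref{pointwise}(a). So $\phi$, $j$, $D$, $\cK$ and $dk$ are bounded, and $|\cS|\lesssim1+|u|$. By \eqref{radial}, $y^2|u|\lesssim\cN$. Integrating this bound for $w_x$ from $x=L/2$ gives $y|w|\lesssim\cN$. Therefore
\[
\en\lesssim y^5|u|^2+(y^2|w|)(y|w|)\lesssim\cN .
\]
Since $|\phi_x|\lesssim y^3|u|$, equations \eqref{j} and \eqref{D} give
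\[
|j_x|\lesssim y^4(|u|+\cN),\qquad |D_x|\lesssim|u|+\cN .
\]
Hence
\[
|\nabla\cK|+|\nabla\cS|\lesssim1+|u|+|D_x|+|w|\left(|j_x|+|\phi_x|\right)\lesssim|u|+\cN .
\]
It follows that
\[
|\cF|+|\nabla\cF|\lesssim|\nabla u|+|u|+\cN+y^2|u|^2+\cN|u|\lesssim|\nabla u|+\cN(1+|u|).
\]
This also has $L^2$ norm $O(\cN)$, which proves \eqref{claim}.
\end{proof}

\subsection{Higher regularity estimates}
The coefficients of \eqref{system} are one derivative smoother than $u$, in the following sense.

\begin{lemma}\label{gain}
Let $\ell\ge2$. On sets of even pairs $(w,v)$ with $\|u\|_{\ell-1}$ bounded, the norms
\[
[k]_\ell,\qquad [dk]_\ell,\qquad \|\cK\|_\ell,\qquad \|\cS\|_\ell
\]
are bounded. In these norms, $k$, $dk$, $\cK$ and $\cS$ are Lipschitz functions of $u\in H^{\ell-1}$ on such sets.
\end{lemma}

\begin{proof}
Note that $\|w\|_\ell\lesssim\|u\|_{\ell-1}$. By \eqref{mult}, $[\phi]_\ell$ is bounded. Summing power series bounds $[U_1]_\ell$ and $[Z_1]_\ell$. By \eqref{eQ}, with \eqref{prod1} for $\ell=2$ and \eqref{prod} for $\ell\ge3$,
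\[
\|\cJ\,dx\|_{\ell-1}\lesssim\|u\|_{\ell-1}+\|u\|_{\ell-1}^2 .
\]
Since $1/\bar c$ is an even multiple of $\omega^2$, \eqref{j} and \eqref{mult} bound $[\log j]_\ell$, and hence $[j]_\ell$.

Now \eqref{D} bounds $|D(0)|$ and $\|dD\|_{\ell-1}$. By \eqref{radial}, $|D-D(0)|\lesssim y^{-1}\|dD\|_1$, and $y^{-1}\in L^2(\Sph)$. So $\|D\|_\ell$ is bounded. The stated bounds follow from $k=j+D/\bar c$, \eqref{K}, \eqref{S} and \eqref{mult}.

Each step applies a bounded linear map, a bounded bilinear map, or an entire function in a submultiplicative norm. Each step is therefore Lipschitz on bounded sets.
\end{proof}

\begin{proposition}\label{local}
For even initial values $(w,v)$, the system \eqref{system} has a unique smooth invariant solution on a maximal interval $[0,t^*)$. If $t^*<\infty$, then $\|u(t)\|_1$ is unbounded on this interval.
\end{proposition}

\begin{proof}
A linear symmetric hyperbolic system with smooth coefficients and smooth data on a closed manifold has a unique smooth solution. Start with $u^{(0)}=u(0)$. Let $u^{(\nu+1)}$ solve \eqref{system} with the given data and with $k,\cK,\cS$ computed from $u^{(\nu)}$. It is invariant by uniqueness. Its middle component remains $\nabla w$, because by \eqref{K} both have time derivative $\nabla(kv)$.

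By \eqref{lin}, \eqref{mult} and Lemma \ref{gain}, for each $\ell\ge2$ there is an increasing function $\Xi_\ell$ with
\begin{equation}\label{iter}
\|u^{(\nu+1)}(t)\|_\ell\le C_\ell\|u(0)\|_\ell+\int_0^t\Xi_\ell\big(\|u^{(\nu)}\|_{\ell-1}\big)\big(1+\|u^{(\nu+1)}\|_\ell\big)\,dt .
\end{equation}
The case $\ell=2$ bounds the iterates in $H^2$ on an interval $[0,t_1]$, where $t_1$ depends only on an upper bound for $\|u(0)\|_2$. Induction on $\ell$ bounds them in every $H^\ell$ on the same interval. The Lipschitz bounds and the bound in $H^3$ then give
\[
\|(u^{(\nu+1)}-u^{(\nu)})(t)\|_2\le C\int_0^t\|u^{(\nu)}-u^{(\nu-1)}\|_2\,dt .
\]
So the iterates converge to a smooth solution. The same estimate proves uniqueness.

The solution itself satisfies \eqref{iter} with the superscripts removed. If $\|u\|_1$ is bounded on a finite interval $[0,t^*)$, then so is $\|u\|_2$, and the solution extends beyond $t^*$.
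\end{proof}

\begin{remark}\label{freedata}
Take any odd $\sigma$ with $\max|\sigma|<1$ and any even $w,v$ with $\|u\|_1$ small. Then $k>0$ by Lemma \ref{gain}. Proposition \ref{local} and the proof of Proposition \ref{equiv} show that these functions come from untrapped admissible data. In particular, all small smooth compactly supported $\phi$ and $P$ occur.
\end{remark}

\subsection{Proof of Theorems \ref{main} and \ref{stable}}
The data are untrapped by Lemma \ref{lower}, so $k>0$ initially. Let $u$ be the maximal solution. As long as $k>0$, the mass is conserved by Proposition \ref{equiv}, and Lemma \ref{lower} gives $k\ge k_0$. By continuity, $k\ge k_0$ on all of $[0,t^*)$. Theorem \ref{apriori} and Proposition \ref{local} now give $t^*=\infty$. The same argument applies backward in time. Proposition \ref{equiv} then yields the solution on $\R\times\Sigma$ and property (i).

By \eqref{hx}, radial light rays satisfy $dx/dt=\pm k/(1\mp\sigma)$. So they cross $[0,L]$ in time at most $2L/k_0$.

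It remains to estimate proper time on the bolt. Let $I$ be a time interval of length one, and let $\rho_2$ correspond to $x=L/2$. Multiply the second equation of \eqref{evol} by $\rho$ and integrate over $I\times[0,\rho]$, with $\rho\le\rho_2$. The energy bound and Lemma \ref{pointwise} give
\[
\Big|\rho\int_IcX\,dt\Big|\le2\sup_I\int_0^\rho|P+\sigma X|\,\rho\,d\rho+\sup_I\int_0^\rho\lambda|\tilde V|\,\rho\,d\rho\lesssim\rho .
\]
Divide by $\rho$, write $cX=(c\psi)_\rho-c_\rho\psi-\sigma cP$, and integrate over $[0,\rho_2]$. Since $|c_\rho|\lesssim1$, $|\psi|\lesssim\rho^{-1/4}$ and $|\sigma|\lesssim\rho$, we obtain
\[
\Big|\int_Ic(t,0)\,\psi(t,0)\,dt\Big|\lesssim1 .
\]
The proper time that elapses on the bolt during $I$ is $n^{-1}\int_Ic(t,0)e^{-2\psi(t,0)}dt$, and $c(t,0)\simeq1$. By Jensen's inequality, this has a positive lower bound independent of $I$. This proves (ii) and completes the proof of Theorem \ref{main}.

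Since the mass is conserved, Theorem \ref{coercive} gives
\[
E(t)\le C(M-\bar M)\le C^2E(0).
\]
The last assertion of Theorem \ref{stable} follows from Lemma \ref{pointwise}(c). \qed

\section{Uniqueness of static solutions}

We prove Theorem \ref{static} by a comparison argument, with $q$ as the independent variable. Put
\[
J=N\rho,\qquad Y=Na^2,\qquad W=\frac{Jq_s}{2q},\qquad A_1=\frac{JN_s}{N},\qquad A_2=J\psi_s .
\]
Rescale $t$ so that $Y=1$ at the bolt. Then $W=n$ and $A_1=A_2=0$ there. Equations \eqref{waves} and the static equation $\Delta_{g_0}N=4N$ give
\[
W_s=-4\kappa Ja^{-2}(1-q),\qquad (A_1)_s=4J,\qquad (A_2)_s=JV .
\]

We first show that $W>0$. This is clear if $\kappa=0$, so let $\kappa=1$. Since $q(0)=0$ and $q\to1$ at infinity, the maximum principle gives $q\le1$. If $q=1$ at some point, then $q_s=0$ there, and uniqueness for the equation gives $q\equiv1$, which is impossible. So $q<1$, and $W$ is strictly decreasing. If $W$ vanished somewhere, $q$ would decrease from there on and could not tend to $1$.

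Hence $q\in[0,1)$ is a coordinate. Using $J^2=Y^2a^2q$, we find
\begin{equation}\label{coop}
\begin{gathered}
(W^2)_q=-4\kappa(1-q)Y^2,\qquad (A_1)_q=\frac{2a^2Y^2}{W},\qquad (A_2)_q=\frac{(2a^2+\kappa(2-q))Y^2}{W},\\
(\log a)_q=\frac{A_2}{2qW},\qquad (\log Y)_q=\frac{A_1+2A_2}{2qW}.
\end{gathered}
\end{equation}
At infinity $a\to\infty$ and $A_2/(aY)=q^{1/2}\psi_s\to1$. Therefore
\begin{equation}\label{tail}
\frac1{a(q)}=(1+o(1))\int_q^1\frac{Y}{2W}\,dq\qquad\text{as }q\to1 .
\end{equation}

Consider two static solutions, the second marked by a star, and suppose that $a^*(0)>a(0)$. By \eqref{coop}, the derivatives of $A_1$, $A_2$ and $Y$ at $q=0$ are strictly larger for the second solution. So the four differences
\[
\log(a^*/a),\qquad \log(Y^*/Y),\qquad A_1^*-A_1,\qquad A_2^*-A_2
\]
are positive for small $q>0$. As long as they are positive, the first equation in \eqref{coop} gives $W^*\le W$, and the other equations show that all four differences increase. They are therefore positive and increasing on $(0,1)$.

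In particular, $Y^*/W^*\ge(1+\delta)Y/W$ near $q=1$, for some $\delta>0$. By \eqref{tail}, $a^*<a$ near $q=1$. This is a contradiction.

So every static solution has the same value $a(0)=a_0$ as the soliton. Let $\Delta(q)$ be the supremum over $[0,q]$ of the differences in $a$, $Y$ and $W$ between the solution and the soliton. On compact subintervals of $[0,1)$, \eqref{coop} bounds the differences in $A_1$ and $A_2$ by $Cq\Delta(q)$. It then gives $\Delta(q)\le C\int_0^q\Delta$, so $\Delta=0$. Since $N=Y/a^2$, $b=aq^{1/2}$ and $ds=J\,dq/(2qW)$, the two metrics agree. \qed

\end{document}
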